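\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
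\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}

\title[Jump loci of $\bF_p$-sheaves and \'etale homotopy types]{Jump loci of $\bF_p$-sheaves, and finiteness of varieties with a given \'etale homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Raynaud, Pop--Sa\"idi and Tamagawa proved that only finitely many projective curves of genus at least two over $\Fbar$ have a given fundamental group. We prove an analogue in higher dimension, for subvarieties of simple ordinary abelian varieties in large characteristic, with the \'etale homotopy type in place of the fundamental group. It applies to all smooth hypersurfaces of dimension at least three, although their fundamental groups are abelian and constant in families. In other dimensions and codimensions, it applies to varieties embedded in their Albanese variety, outside a sparse set of Euler characteristics.

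The proof refines generic vanishing for $\Fbar$-sheaves. We show that the middle cohomology of rank one local systems jumps infinitely often exactly when the subvariety is defined over $\Fbar$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{\'Etale homotopy types in positive characteristic}

In characteristic zero, the geometric fibres of a connected smooth projective family all have the same \'etale homotopy type. In characteristic $p>0$, curves behave in the opposite way. After work of Raynaud \cite{Ray02} and Pop--Sa\"idi \cite{PS03}, Tamagawa \cite{Tam04} showed that only finitely many smooth projective curves of genus at least two over $\Fbar$ have a given fundamental group. See \cite{ST15} for curves over larger fields.

It is natural to ask whether this rigidity persists in higher dimension. The fundamental group alone is not enough. By the Lefschetz theorem, every smooth ample hypersurface in an ordinary abelian variety of dimension $g\geq 3$ has fundamental group $\bZ_p^g\times\prod_{\ell\neq p}\bZ_\ell^{2g}$. Following Schmidt and Stix \cite{SS16}, we use the \'etale homotopy type instead. Their results concern finitely generated fields of characteristic zero and rest on the Galois action. Here the ground field is algebraically closed, so that all the information has to come from the geometric homotopy type.

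We begin with the case that is simplest to state.

\begin{theorem*}[Corollary \ref{cor:hypersurfaces}]
Fix $e\geq1$, and let $p$ be large with respect to $e$. Consider smooth hypersurfaces with topological Euler characteristic $\pm e$ in simple ordinary abelian varieties of dimension at least four over $\Fbar$. Up to isomorphism, only finitely many of them have any given \'etale homotopy type.
\end{theorem*}

Both the abelian variety and the hypersurface are allowed to vary. To treat other codimensions, we need some terminology.

\begin{defn*}
A \emph{pair} $(A,X)$ over an algebraically closed field consists of a simple abelian variety $A$ and a smooth connected closed subvariety $X\subsetneq A$ of dimension at least two, such that $\Alb(X)\to A$ is an isogeny. We write
\[ g=\dim A,\qquad n=\dim X,\qquad e=|\chi_{\mathrm{top}}(X)|,\qquad r=\chi(X,\omega_X), \]
and we let $\Gamma(X)$ be the finite group of points $a\in A$ with $X+a=X$.
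\begin{itemize}
\item The pair has \emph{complexity at most $\delta$} if there is an embedding $A\subseteq\bP^\delta$ in which $A$ and $X$ have degree at most $\delta$.
\item The pair is \emph{admissible} if either $X$ is a hypersurface and $n\geq 3$, or $e/|\Gamma(X)|$ does not belong to the set
\[ \mathsf{E}=\{27\}\cup\{2^a\mid a\geq 0\}\cup\Big\{\tbinom{a}{b}\ \Big|\ 2\leq b\leq a-2\Big\}. \]
\end{itemize}
\end{defn*}

The set $\mathsf{E}$ has $O(\sqrt{x})$ elements below $x$. It serves only to exclude small monodromy groups. For $N$ prime to $p$, put
\[ X_N=[N]^{-1}(X)\subseteq A \qquad\text{and}\qquad \beta_N(X)=\dim_{\bF_p}H^n(X_{N,\et},\bF_p). \]
If $A=\Alb(X)$, these integers are invariants of the \'etale homotopy type of $X$. Our main result says that they determine $X$ up to finitely many possibilities.

\begin{theorem*}[Theorem \ref{thm:finiteness}]
Fix $\delta$, and let $p$ be large with respect to $\delta$. Consider admissible pairs $(A,X)$ over $\Fbar$ of complexity at most $\delta$, with $A$ ordinary.
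\begin{enumerate}
\item Up to isomorphism, only finitely many of them have any given sequence $(\beta_N(X))_N$.
\item Up to isomorphism, only finitely many of those with $A=\Alb(X)$ have any given \'etale homotopy type of $X$.
\end{enumerate}
\end{theorem*}

Unlike Tamagawa's theorem, this does not cover every characteristic, and our lower bound on $p$ is not effective. We do not know whether the homotopy type determines $X$ uniquely as a scheme.

\subsection{The middle cohomology of rank one local systems}

Our starting point is Baudin's generic vanishing theorem for perverse $\Fbar$-sheaves \cite{Bau23}. Rank one $\Fbar$-local systems $\cL$ on $A$ are identified there with the points $L$ of $\hA^{(p)}$, the prime-to-$p$ torsion of the dual abelian variety. For a smooth subvariety $X\subseteq A$, that theorem gives $H^i(X_\et,\cL)=0$ when $i\neq n$ and $\cL$ is general. We study the group which remains, that is, the function
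\[ h_X\colon \hA^{(p)}\to\bZ,\qquad h_X(L)=\dim H^n(X_\et,\cL). \]
It turns out to detect the field of definition.

\begin{theorem*}[Theorem \ref{thm:dichotomy}]
Let $(A,X)$ be an admissible pair of complexity at most $\delta$ over an algebraically closed field of characteristic $p$, with $A$ ordinary and $p$ large with respect to $\delta$. Then $h_X$ is constant outside a finite set if and only if $(A,X)$ is not defined over $\Fbar$.
\end{theorem*}

The main difficulty is the case in which $A$ is constant and $X$ moves inside it. This case does not arise for a curve in its Jacobian, by Torelli's theorem. We settle it by computing $h_X$ almost everywhere.

\begin{theorem*}[Theorem \ref{thm:ordinary}]
Let $(A,X)$ be an admissible pair of complexity at most $\delta$ in characteristic $p$, with $p$ large with respect to $\delta$. Assume that $A$ is defined over $\Fbar$, but that no translate of $X$ is. Then
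\[ \dim H^n(X_\et,\cL)=\chi(X,\omega_X) \]
for all but finitely many $\cL$.
\end{theorem*}

Let us describe the proof. Spread $X$ out to a family. Each $L$ for which Frobenius is not injective on $H^n(X,L)$ gives an incidence between the Hodge filtration and the conjugate filtration of a twisted de Rham cohomology bundle. The conjugate filtration is horizontal. A sequence of counterexamples with $p\to\infty$ therefore has a limit over $\bC$, which is an analytic family of subvarieties satisfying arbitrarily many relations among twisted periods. The big monodromy theorems of Lawrence--Sawin \cite{LS} and Javanpeykar--Kr\"amer--Lehn--Maculan \cite{JKLM} show that these relations are independent. This contradicts the Ax--Schanuel theorem of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{BCFN}.

Several ideas here come from earlier work. Ogus used the horizontality of the conjugate filtration to study Hasse loci \cite{Ogu01}. The combination of big monodromy with Ax--Schanuel is due to Lawrence--Venkatesh \cite{LV20}, and was applied to subvarieties of abelian varieties over number fields in \cite{LS} and \cite{KM}. Frobenius actions on Fourier--Mukai transforms are the basis of \cite{HP16}. Finally, the divisor constructed in Section \ref{sec:FM} plays the role of Raynaud's theta divisor \cite{Ray82}, and we use its torsion points as in \cite{Ray02}, \cite{PS03} and \cite{Tam04}.

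\subsection{Varieties with transcendental moduli}

Tamagawa conjectured that the fundamental group also distinguishes curves with transcendental moduli. The corresponding statement for homotopy types of hypersurfaces is false.

\begin{theorem*}[Theorem \ref{thm:nonclosed}]
Let $A$ be a simple abelian variety of dimension $g\geq4$ over $\Fbar$, and let $M$ be an ample line bundle, with $p$ large with respect to $(M^g)$. Assume that the locus $U\subseteq|M|$ of smooth members has positive dimension. Then there is a finite set $\Xi\subseteq U(\Fbar)$ such that the geometric generic hypersurfaces of all irreducible closed subsets of $U$ containing $\Xi$ have the same \'etale homotopy type.
\end{theorem*}

These subsets include $U$ itself, and also curves.

\subsection{Notations}
\begin{itemize}
\item We write $k=\Fbar$. The letter $K$ denotes an algebraically closed field, and $F$ the absolute Frobenius.
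\item An isomorphism of pairs need not preserve the origin. A pair over $K$ is \emph{defined over $k$} if it is isomorphic to the base change of a pair over $k$.
\item We fix $\delta$. ``For large $p$'' means for all $p$ above a bound depending only on $\delta$.
\item The Poincar\'e bundle on $A\times\hA$ is $\cP$, and $\cP_x\in\Pic^0(\hA)$ is its restriction to $\{x\}\times\hA$. The Fourier--Mukai transform is $\FM(\cF)=R\mathrm{pr}_{2,*}(\mathrm{pr}_1^*\cF\otimes\cP)$.
\item The \emph{orbit} of $L\in\hA^{(p)}$ is the finite set $\{L^{p^i}\mid i\geq0\}$.
\item The structure morphism of a family of subvarieties of $A$ is always called $\pi$. Line bundles and local systems on $A$ are pulled back to such a family without change of notation.
\item \'Etale homotopy types are profinitely completed, and considered up to weak equivalence.
\end{itemize}

\section{Preliminaries}

\subsection{Bounded families and their limits}\label{sec:bounded}

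Smooth connected subvarieties of $\bP^\delta$ of degree at most $\delta$ form a bounded family over $\bZ$. Together with \cite[Theorem 6.14]{MFK}, this gives a scheme $\cS$ of finite type over $\bZ$ and an abelian scheme $\cA\subseteq\bP^\delta_\cS$ whose geometric fibres include every abelian variety embedded with degree at most $\delta$. Let $\cU$ be the open subscheme of the Hilbert scheme of $\cA/\cS$ parametrizing smooth connected $X\subsetneq A$ of dimension at least two and degree at most $\delta$, with first Betti number $2\dim A$. It is of finite type over $\bZ$.

A subvariety of positive dimension generates a simple abelian variety. Hence the pairs of complexity at most $\delta$ are given by the geometric points of $\cU$ at which $A$ is simple. The integers $g$, $n$, $e$ and $r$ are locally constant on $\cU$, so they are bounded.

We pass to characteristic zero by ultraproducts. Take a non-principal ultrafilter on an infinite set of primes, and local rings $R_p$ with ultraproduct $R_\infty$. If $Y$ is of finite type over $\bZ$, then $Y(R_\infty)$ is the ultraproduct of the sets $Y(R_p)$. We call the point defined by a sequence $y_p\in Y(R_p)$ its \emph{limit}. When the $R_p$ are fields, the limit lies in a given constructible subset of $Y$ if and only if almost all $y_p$ do. If each $R_p$ is algebraically closed of characteristic $p$, then $R_\infty$ is algebraically closed of characteristic zero. For $R_p=\Fbar$, it has the cardinality of the continuum, and we identify it with $\bC$.

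\begin{rem}\label{rem:simple}
A limit of simple geometric fibres of $\cA$ is simple. Indeed, a proper non-zero abelian subvariety of the limit is a point of a constructible subset of a finite type piece of the Hilbert scheme. It is therefore a limit of proper non-zero abelian subvarieties.
\end{rem}

For a pair $(A,X)$, consider the closed set
\[ \Sigma(X)=\{L\in\hA\mid H^i(X,\Omega_X^j\otimes L)\neq0\text{ for some }i+j\neq n\}. \]
For $L\notin\Sigma(X)$, we have $\dim H^n(X,L)=r$.

\begin{lem}\label{lem:sigma}
For large $p$, the set $\Sigma(X)$ is finite for every pair of complexity at most $\delta$ in characteristic $p$.
\end{lem}
\begin{proof}
The dimension of $\Sigma(X)$ is a constructible function on $\cU$. By Remark \ref{rem:simple}, a limit of counterexamples would be a pair in characteristic zero with $\Sigma(X)$ infinite. We may assume that this pair is defined over $\bC$.

Since $\Omega^1_X$ is globally generated, a general one-form has finitely many zeros. The Nakano-type generic vanishing theorem of \cite{GL87} and Serre duality then give $\Sigma(X)\neq\hA$. Here we use that $\hA\to\Pic^0(X)$ is an isogeny. Moreover, $\Sigma(X)$ is a finite union of translates of abelian subvarieties \cite{GL91}, \cite{Sim93}. It is finite because $\hA$ is simple, a contradiction.
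\end{proof}

\subsection{Results about monodromy}

In this subsection we work over $\bC$. The \emph{monodromy group} of a local system is the Zariski closure of the image of the fundamental group. The next statement is the only place where admissibility is needed.

\begin{theorem}[\cite{LS}, \cite{JKLM}]\label{thm:monodromy}
Let $A$ be a simple abelian variety, $Z$ a smooth connected variety, and $\cX\subseteq A\times Z$ a closed subvariety, smooth over $Z$, with geometric generic fibre $X$. Assume that $(A,X)$ is an admissible pair, that $\Gamma(X)=0$, and that no translate of $X$ is defined over $\bC$.

Let $\chi=(\chi_1,\dots,\chi_m)$ be a complex character of the topological fundamental group of $A^m$. Assume that no positive power of $\chi$ is trivial on the fundamental group of a non-zero abelian subvariety of $A^m$. Then each $R^n\pi_*\chi_i$ has rank $e$, and the monodromy group of their direct sum contains a product $G_1\times\dots\times G_m$, where $G_i$ is $\SL_e$, $\Sp_e$ or $\SO_e$ and acts irreducibly on the $i$-th summand.
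\end{theorem}
\begin{proof}
We explain how this is contained in the references. Let $G$ be the derived group of the identity component of the Tannaka group of the perverse sheaf $\overline{\bQ}_{\ell,X}[n]$. It comes with a faithful representation of dimension $e$.

As $A$ is simple, the normal bundle of $X$ is ample \cite{Har71}. We also have $g\geq3$ and $\Gamma(X)=0$, and $\Alb(X)\to A$ is an isogeny. Under these hypotheses, $G$ is simple and its representation is minuscule \cite[\S1.4]{JKLM}. Apart from the standard representations of $\SL_e$, $\Sp_e$ and $\SO_e$ and their duals, the minuscule representations are wedge powers, spin and half-spin representations, and representations of dimensions $27$ and $56=\binom83$. All their dimensions lie in $\mathsf E$. So $G$ is $\SL_e$, $\Sp_e$ or $\SO_e$ if $e\notin\mathsf E$. For hypersurfaces with $g\geq4$, the same conclusion is \cite[Theorem 3.5]{LS}.

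Given this, the theorem of the fixed part (\cite[Theorem 4.7]{LS}, and \cite[\S4]{JKLM} for any codimension) proves our statement for all continuous $\ell$-adic characters outside a finite union of torsion translates of linear subvarieties. A linear subvariety is the set of characters trivial on a given non-zero abelian subvariety of $A^m$.

Finally, the values of $\chi$ generate a finitely generated subring of $\bC$. For a suitable prime $\ell$ and a suitable isomorphism $\bC\cong\overline{\bQ}_\ell$, this subring lies in the ring of integers of a finite extension of $\bQ_\ell$. Then $\chi$ becomes a continuous $\ell$-adic character. By assumption it lies on no torsion translate of a linear subvariety. We conclude by comparing \'etale and singular cohomology.
\end{proof}

\begin{lem}\label{lem:transverse}
Let $G$ be $\SL_e$, $\Sp_e$ or $\SO_e$, and let $0<2r<e$. Let $E,E'\subseteq\bC^e$ be any subspaces of dimensions $r$ and $e-r$. Then $hE\cap E'=0$ for general $h\in G$.
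\end{lem}
\begin{proof}
Otherwise every point of the orbit of $E$ meets every point of the orbit of $E'$ non-trivially. The same then holds for the orbit closures in the two Grassmannians. Choose opposite Borel subgroups $B$ and $B^-$. The first orbit closure contains a $B$-stable subspace, and the second contains a $B^-$-stable subspace.

Since $2r<e$, the only $B$-stable subspace of dimension $r$ is the sum of the $r$ highest weight spaces. Dually, the only $B^-$-stable subspace of dimension $e-r$ is the sum of the other weight spaces. These two subspaces are complementary, a contradiction.
\end{proof}

We use the Ax--Schanuel theorem in the following form \cite[Theorem A]{BCFN}. Let $H$ be a connected semisimple group, and let $P\to Z$ be a principal $H$-bundle with a flat algebraic connection whose leaves are Zariski dense. Let $V\subseteq P$ be an irreducible algebraic subvariety, and $Y$ an irreducible analytic subvariety of the intersection of $V$ with a leaf. If the image of $Y$ is Zariski dense in $Z$, then
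\begin{equation}\label{eq:AS}
\dim V\geq\dim Y+\dim H.
\end{equation}

\begin{prop}\label{prop:AS}
Let $Z$ be a smooth connected variety. Let $\cV_1,\dots,\cV_m$ be flat algebraic bundles of rank $e$ on $Z$ with regular singularities, such that the monodromy group of their sum contains $G_1\times\dots\times G_m$ as in Theorem \ref{thm:monodromy}. Let $\cF_i\subseteq\cV_i$ be algebraic subbundles of corank $r$, with $0<2r<e$.

Let $Y\subseteq Z$ be a connected locally closed complex submanifold which is Zariski dense. Suppose that near $Y$ there are horizontal holomorphic subbundles $E_i\subseteq\cV_i$ of rank $r$, with $E_i\cap\cF_i\neq0$ at every point of $Y$ for every $i$. Then $m\leq\dim Z-\dim Y$.
\end{prop}
\begin{proof}
Every non-empty open subset of $Y$ is still Zariski dense. We may thus shrink $Y$ to a ball around a point $y$, and replace $Z$ by a finite \'etale cover so that the monodromy group is connected. This group acts faithfully on a sum of irreducible representations. It is therefore reductive, and its centre acts by scalars on each summand. Hence its image $H$ in $\prod_i\PGL(\cV_{i,y})$ is semisimple.

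Consider the bundle whose fibre at $z$ consists of the tuples of projective isomorphisms $u_i\colon\bP(\cV_{i,y})\to\bP(\cV_{i,z})$. Let $P$ be the Zariski closure of the leaf through the identity at $y$. Since the singularities are regular, the differential Galois group equals the monodromy group \cite{Del70}. So $P$ is a principal $H$-bundle with Zariski dense leaves. Define a closed subset of $P$ by
\[ V=\{(z,u_1,\dots,u_m)\in P\mid u_i(E_{i,y})\cap\cF_{i,z}\neq0\text{ for all }i\}. \]
By Lemma \ref{lem:transverse}, $V$ meets each orbit of $G_1\times\dots\times G_m$ in a product of $m$ proper closed subsets. Hence
\[ \dim V\leq\dim Z+\dim H-m. \]
On the other hand, parallel transport lifts $Y$ into the leaf, and this lift is contained in an irreducible component of $V$. Now apply \eqref{eq:AS}.
\end{proof}

\subsection{Results about torsion points}

The following lemma goes back to Anderson--Indik \cite{AI85} and Raynaud \cite{Ray82}. We include the short proof.

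\begin{lem}\label{lem:torsion}
Let $B$ be a simple abelian variety of dimension $g$ over $k$, and let $D\subsetneq B$ be a closed subset.
\begin{enumerate}
\item If $\dim D>0$, then $D$ contains infinitely many points of order prime to $p$.
\item The number of points of $D\cap B[N]$ is $O(N^{2g-2})$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $f\colon C\to B$ be the normalization of an irreducible curve in $D$. The Jacobian of $C$ surjects onto $B$, so $\pi_1(C)$ has open image in $\pi_1(B)$. After lifting $f$ along an \'etale isogeny, we may assume that $\pi_1(C)\to\pi_1(B)$ is surjective. Choose a model over $\bF_q$, with Frobenius endomorphism $\varphi$ of $B$. The curve
\[ C'=\{(c,y)\in C\times B\mid f(c)=y-\varphi(y)\} \]
is the pullback of a connected \'etale cover of $B$, so it is smooth and geometrically connected.

The order of $\varphi$ on $B(k)[p^j]$ is a power of $p$ times its order on $B(k)[p]$. Hence, for every large prime $\ell$, the maps $\varphi$ and $\varphi^\ell$ have the same fixed points in $B(k)[p^\infty]$. If $(c,y)\in C'(\bF_{q^\ell})$, the $p$-primary part of $y$ is then fixed by $\varphi$, and so $f(c)$ has order prime to $p$. By the Weil bound, the number of such points tends to infinity with $\ell$.

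(2) We may assume that $D$ is irreducible, of dimension $d\leq g-1$. Let $M$ be symmetric and very ample. Pulling back the members of $|M|$ through the origin by $[N]$ gives a subsystem of $|M^{N^2}|$ with base locus $B[N]$. Then $d$ general members of this subsystem meet $D$ in a finite set, which contains $D\cap B[N]$ and has at most $N^{2d}(D\cdot M^d)$ points.
\end{proof}

Over larger fields the opposite of (1) holds. This is the case of simple abelian varieties in the Manin--Mumford theorem in positive characteristic.

\begin{theorem}[\cite{Hru96}, \cite{PR04}]\label{thm:MM}
Let $B$ be a simple abelian variety over an algebraically closed field of characteristic $p$, which is not isogenous to one defined over $k$. Then a proper closed subset of $B$ contains only finitely many torsion points of order prime to $p$.
\end{theorem}

\section{Frobenius on the Fourier--Mukai transform}\label{sec:FM}

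In this section we show that the jumps of $h_X$ are governed by a proper closed subset of $\hA$ which contains a divisor. Fix a pair $(A,X)$ over a field $K$ of characteristic $p$, such that $\Sigma(X)$ is finite.

\subsection{The generic rank}

Put $\cH=R^n\FM(\cO_X)$. Top direct images commute with base change, so the fibre of $\cH$ at $L$ is $H^n(X,L)$. We have $\cP^{p^j}\cong(1\times[p^j])^*\cP$. Raising sections of $\cP|_{X\times\hA}$ to the power $p^j$ therefore defines an $\cO_{\hA}$-linear map
\[ \Phi_j\colon F^{j,*}\cH\to[p^j]^*\cH. \]
Its fibre $\Phi_j(L)$ is the linearization of the Frobenius map $H^n(X,L)\to H^n(X,L^{p^j})$.

By the Artin--Schreier sequence, $H^n(X_{N,\et},\bF_p)\otimes K$ is the largest subspace of
\[ H^n(X_N,\cO_{X_N})=\bigoplus_{L\in\hA[N]}H^n(X,L) \]
on which Frobenius is bijective. Decomposing under the covering group gives
\begin{equation}\label{eq:dictionary}
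h_X(L)=\lim_{j\to\infty}\rk\Phi_j(L)\qquad\text{and}\qquad\beta_N(X)=\sum_{L\in\hA[N]}h_X(L).
\end{equation}
The generic rank of $\Phi_j$ is non-increasing in $j$. Let $\rho$ be its eventual value, and fix $a\geq1$ such that $\Phi_a$ has generic rank $\rho$.

\begin{lem}\label{lem:rho}
The sheaf $\cH$ is torsion-free, and $r\geq\rho\geq1$.
\end{lem}
\begin{proof}
Let $j\geq0$. We claim that $\FM(F^j_*\cO_X)$ is a torsion-free sheaf placed in degree $n$; compare \cite{PP11}. Since $H^i(X,F^j_*\cO_X\otimes L)=H^i(X,L^{p^j})$, the transform is locally a complex of free modules in degrees $0,\dots,n$. Outside a finite set, it is a vector bundle in degree $n$. As $n<g$, the acyclicity lemma shows that the complex is exact in degrees less than $n$. Its cohomology in degree $n$ thus has projective dimension at most $n<g$. It has positive depth at every closed point, and the claim follows.

The map $\cO_X\to F^j_*\cO_X$ is non-zero, and $\FM$ is an equivalence \cite{Muk81}. Its transform is therefore a non-zero map of torsion-free sheaves, so it is non-zero on a general fibre. This fibre is the Frobenius map $H^n(X,L)\to H^n(X,L^{p^j})$. Hence $\rho\geq1$. Finally, $r$ is the rank of $\cH$.
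\end{proof}

\subsection{The jump locus}

\begin{prop}\label{prop:jump}
There is a closed subset $D\subseteq\hA$ of dimension $g-1$ with the following property. For all but finitely many $L\in\hA^{(p)}$, we have $h_X(L)\leq\rho$, with equality if and only if the orbit of $L$ is disjoint from $D$.
\end{prop}
\begin{proof}
Let $\hA^\circ$ be the set of $L$ such that $L^{p^i}\notin\Sigma(X)$ for $0\leq i\leq2a$. Its complement is finite, and $\Phi_1,\dots,\Phi_{2a}$ are maps of vector bundles over it. Let $D$ be the closure of
\[ \{L\in\hA^\circ\mid\rk\Phi_{2a}(L)<\rho\}. \]
Then $D\neq\hA$.

All but finitely many $L\in\hA^{(p)}$ have their orbit inside $\hA^\circ$. Fix such an $L$. By \eqref{eq:dictionary}, we have $h_X(L)\leq\rho$, and the inequality is strict if the orbit meets $D$. If it does not, then $\Phi_a$ and $\Phi_{2a}$ both have rank exactly $\rho$ at every point of the orbit. In the sequence
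\[ H^n(X,L)\to H^n(X,L^{p^a})\to H^n(X,L^{p^{2a}})\to\cdots, \]
each map is then injective on the image of the previous one. So $h_X(L)=\rho$.

It remains to find a divisor inside $D$. Let $\cI\subseteq[p^a]^*\cH$ be the image of $\Phi_a$. It is torsion-free of rank $\rho\geq1$.

\emph{Step 1: $\det\cI$ is not numerically trivial.} For $x\in X$, a generator of $\Ext^n_X(K(x),\cO_X)$ induces a map $\cP_x\to\cH$. On the fibre at $L$, this map is Serre dual to the evaluation of $H^0(X,\omega_X\otimes L^{-1})$ at $x$. So the images of these maps span every fibre of $\cH$.

Fix a point $L$ at which $\cI$ is locally free. We can then choose $x_1,\dots,x_\rho\in X$ such that the induced map
\[ \bigoplus_iF^{a,*}\cP_{x_i}=\bigoplus_i\cP_{p^ax_i}\to\cI \]
is an isomorphism at $L$. This remains true when $x_1$ moves in an open subset of $X$. Taking determinants, we see that $\det\cI\otimes\cP_y^{-1}$ has a non-zero section for infinitely many $y\in A$. If $\det\cI$ were numerically trivial, there would be only one such $y$.

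\emph{Step 2: construction of the divisor.} We have
\[ \Phi_{a+1}=[p^a]^*\Phi_1\circ F^*\Phi_a=[p]^*\Phi_a\circ F^{a,*}\Phi_1. \]
Thus the image of $\Phi_{a+1}$ is both a quotient of $F^*\cI$ and a subsheaf of $[p]^*\cI$. All three sheaves have rank $\rho$. So $\Phi_{a+1}$ factors through a map $F^*\cI\to[p]^*\cI$ which is generically an isomorphism. The determinant of this map vanishes on an effective divisor $\Delta$ numerically equivalent to $(p^2-p)\det\cI$. By Step 1, we have $\Delta\neq0$.

A general point $L$ of $\Delta$ lies in $\hA^\circ$, and $\cI$ is locally free at $L$ and at $L^p$. At such a point, $\rk\Phi_{2a}(L)\leq\rk\Phi_{a+1}(L)<\rho$. Therefore $\Delta\subseteq D$.
\end{proof}

\begin{cor}\label{cor:jump}
\leavevmode
\begin{enumerate}
\item If $K=k$, then for every integer $c$ the sequence $\beta_N(X)-cN^{2g}$ is unbounded.
\item If $A$ is not isogenous to an abelian variety defined over $k$, then $h_X(L)=\rho$ for all but finitely many $L$.
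\end{enumerate}
\end{cor}
\begin{proof}
(1) For $N=p^f-1$, each orbit in $\hA[N]$ has at most $f$ elements. By Lemma \ref{lem:torsion}(2), only $O(fN^{2g-2})$ points of $\hA[N]$ have an orbit meeting $D$. Hence $\beta_N(X)/N^{2g}\to\rho$ along these $N$, which settles the case $c\neq\rho$. For $c=\rho$, write
\[ \beta_N(X)-\rho N^{2g}=\sum_{L\in\hA[N]}(h_X(L)-\rho). \]
As $L$ runs through $\hA^{(p)}$, only finitely many terms are positive, while infinitely many are negative by Lemma \ref{lem:torsion}(1).

(2) By Theorem \ref{thm:MM}, only finitely many orbits meet $D$.
\end{proof}

\section{Non-constant subvarieties of a constant abelian variety}

We now come to the central step. When $A$ is defined over $k$, Theorem \ref{thm:MM} does not apply, and the set $D$ might a priori have a component which stays fixed while $X$ moves. We show that this does not happen.

\begin{theorem}\label{thm:ordinary}
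The following holds for large $p$. Let $A$ be an abelian variety over $k$, let $K\supseteq k$ be algebraically closed, and let $(A_K,X)$ be an admissible pair of complexity at most $\delta$. Assume that no translate of $X$ is defined over $k$. Then the Frobenius map
\[ H^n(X,L)\to H^n(X,L^p) \]
is bijective for all but finitely many $L\in\hA(k)$. In particular, $h_X(L)=\chi(X,\omega_X)$ for all but finitely many $L\in\hA^{(p)}$.
\end{theorem}

The second assertion follows from the first, by Lemma \ref{lem:sigma} and \eqref{eq:dictionary}. The rest of this section proves the first.

\subsection{Reductions}\label{sec:reductions}

We take $p$ large enough for Lemma \ref{lem:sigma}, and larger than every value of $r$ on $\cU$.

\emph{We may assume that $\Gamma(X)=0$.} The group $\Gamma=\Gamma(X)$ acts freely on $X$, so its order divides $r$, which is positive by Lemma \ref{lem:rho}. Thus $\Gamma$ has bounded order prime to $p$, and lies in $A(k)$. Put $A'=A/\Gamma$ and $X'=X/\Gamma$. The first Betti number of $X'$ is at most that of $X$, so $(A'_K,X')$ is again an admissible pair. It has $\Gamma(X')=0$, and no translate of $X'$ is defined over $k$. The triples $(A,X,\Gamma)$ form a bounded family, so the complexity of the quotient is bounded in terms of $\delta$. Finally,
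\[ H^n(X,L)=\bigoplus_{L'}H^n(X',L'), \]
where $L'$ runs through the preimages of $L$ in $\widehat{A'}(k)$. Since $p\nmid|\Gamma|$, the map $L'\mapsto L'^p$ is a bijection onto the preimages of $L^p$. So the theorem for $X'$ implies the theorem for $X$. We enlarge $\delta$ accordingly.

\emph{We may normalize the translate of $X$.} Specializing the projective embedding of $A_K$, we may assume that it is defined over $k$; this does not change degrees. So $A$ corresponds to a point $s\in\cS(k)$. For a point $(A,X)$ of $\cU$, put
\[ \nu(X)=\det\FM(\cO_X)\otimes[-1]^*\det\FM(\cO_X)^{-1}\in\Pic^0(\hA)=A. \]
This defines a morphism $\nu\colon\cU\to\cA$. Since $\FM(\cO_{X+x})=\FM(\cO_X)\otimes\cP_x$, we have
\begin{equation}\label{eq:nu}
\nu(X+x)=\nu(X)+(-1)^n\,2r\,x.
\end{equation}
After a translation, our $X$ is therefore a $K$-point of $\cN=\nu^{-1}(0)$ lying over $s$. Its image in the fibre $\cN_s$ is not a closed point.

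By generic smoothness and Noetherian induction, after inverting finitely many primes we can partition $\cN$ into finitely many locally closed subschemes, each of which is smooth over a locally closed subscheme of $\cS$. We call them the \emph{strata}. We also fix an integer $m$ larger than the dimension of every fibre of $\cU\to\cS$. These choices depend only on $\delta$.

Let $S$ be the closure of the point defined by $X$, taken in the fibre over $s$ of its stratum. It is an integral $k$-variety of positive dimension. After shrinking $S$, we may assume that it is smooth and that every member $X_u$ of the family $\cX\to S$ has $\Gamma(X_u)=0$. Choose a point $u\in S(k)$ and a formal arc
\[ \gamma\colon\Spec k[[t]]\to S\qquad\text{with }\gamma(0)=u\text{ and }\gamma'(0)\neq0. \]

\subsection{Horizontal sections in characteristic $p$}

Let $W$ be the set of $L\in\hA(k)$ such that $L,L^p\notin\Sigma(X_u)$ and such that the Frobenius map $H^n(X,L)\to H^n(X,L^p)$ is not bijective. Since $\Sigma(X_u)$ is finite, we must prove that $W$ is finite.

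Let $L\in W$, and equip $L^p=F^*L$ with its canonical connection. After replacing $S$ by an affine neighbourhood of $u$, depending on $L$, we may assume that $L,L^p\notin\Sigma(X_{u'})$ for every $u'\in S$. The Hodge spectral sequence for
\[ \cV_L=R^n\pi_*(\Omega^\bullet_{\cX/S}\otimes L^p) \]
is then concentrated in total degree $n$. Hence $\cV_L$ is a vector bundle of rank $e$ whose formation commutes with base change. It carries the Gauss--Manin connection \cite{Kat70}, and it has a surjection $q\colon\cV_L\to R^n\pi_*L^p$ onto a bundle of rank $r$.

\begin{lem}\label{lem:horizontal}
Near $u$, the bundle $\cV_L$ has horizontal sections $v_1,\dots,v_r$ which are linearly independent at $u$ and satisfy $q(v_1)\wedge\dots\wedge q(v_r)=0$.
\end{lem}
\begin{proof}
The $p$-th power of a local section of $L$ on $\cX$ is horizontal for the canonical connection relative to $k$. This gives additive maps
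\[ H^n(\cX,L)\to H^n_{\dR}(\cX/k,L^p)\to H^0(S,\cV_L). \]
The image of the second map consists of horizontal sections, by the construction of the Gauss--Manin connection. Shrink $S$ so that $H^n(\cX,L)$ is a free $\cO(S)$-module, and let $v_1,\dots,v_r$ be the images of a basis. Then the $q(v_j)$ are the images of this basis under Frobenius. Their wedge product vanishes at the generic point because $L\in W$, so it vanishes identically.

For the independence at $u$, we need the $p$-linear map $H^n(X_u,L)\to H^n_{\dR}(X_u,L^p)$ to be injective. It is an edge map of the conjugate spectral sequence. By the Cartier isomorphism, the $E_2$-terms of this sequence are the Frobenius twists of the groups $H^i(X_u,\Omega^j_{X_u}\otimes L)$. These vanish for $i+j\neq n$, so the edge map is injective.
\end{proof}

The scheme of homomorphisms $\widehat{\cA}^m\to\widehat{\cA}$ is unramified over $\cS$. It is an increasing union of open and closed subschemes $\Hom_1\subseteq\Hom_2\subseteq\cdots$ of finite type. We fix such an exhaustion, independently of $p$. Each $\Hom_j$ has finite fibres over $\cS$.

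\begin{lem}\label{lem:tuple}
If $W$ is infinite, there are $L_1,\dots,L_m\in W$ such that $(L_1^p,\dots,L_m^p)$ is not killed by any non-zero homomorphism $\hA^m\to\hA$ belonging to $\Hom_p$.
\end{lem}
\begin{proof}
Let $C$ be an irreducible component of positive dimension of the closure of $W$. Since $\hA$ is simple, $C-C$ generates $\hA$. So no non-zero homomorphism $\hA^m\to\hA$ is constant on $[p](C^m)$. Each of the finitely many conditions thus holds on a non-empty open subset of the irreducible variety $C^m$, in which $(W\cap C)^m$ is dense.
\end{proof}

\subsection{Passing to characteristic zero}

\begin{proof}[Proof of Theorem \ref{thm:ordinary}]
Suppose that there are counterexamples for infinitely many $p$. For each of them, make the choices of Subsection \ref{sec:reductions}, choose $L_1,\dots,L_m$ by Lemma \ref{lem:tuple}, and choose sections $v_{i,1},\dots,v_{i,r}$ of $\cV_{L_i}$ by Lemma \ref{lem:horizontal}. We may assume that $g$, $n$, $e$, $r$ and the stratum $\cN_0\to\cS_0$ do not depend on $p$.

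\emph{Step 1: the limit.} Rigidified line bundles with integrable connection on $\cA$ are parametrized by the universal vector extension of $\widehat{\cA}$. Let $\cS^\natural$ be its $m$-th fibre power over $\cS_0$, with universal objects $\cE_1,\dots,\cE_m$. Let
\[ \cN^\natural\subseteq\cN_0\times_{\cS_0}\cS^\natural \]
be the open subset on which no $\cE_i$ has its underlying line bundle in $\Sigma(X)$. It is of finite type over $\bZ$ and smooth over $\cS^\natural$. As above, it carries vector bundles $\cV_i=R^n\pi_*(\Omega^\bullet\otimes\cE_i)$, with Gauss--Manin connections relative to $\cS^\natural$ and surjections $q_i\colon\cV_i\to R^n\pi_*\cE_i$. All of these commute with base change.

For each $p$, our data give a $k[[t]]$-point of $\cN^\natural$ lying over the $k$-point $(A,L_1^p,\dots,L_m^p)$ of $\cS^\natural$. Taking limits coefficient by coefficient defines a ring homomorphism from the ultraproduct of the rings $\Fbar[[t]]$ to $\bC[[t]]$, and this homomorphism commutes with $d/dt$. In local trivializations on $\cN^\natural$, the $v_{i,j}$ are vectors of power series. Their horizontality and the vanishing of the wedge products are polynomial differential equations which do not depend on $p$. So these equations hold in the limit.

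From now on we use the same letters for the limits. We have obtained the following objects over $\bC$:
\begin{itemize}
\item an abelian variety $A$, which is simple by Remark \ref{rem:simple}, with flat line bundles $\cE_1,\dots,\cE_m$;
\item a smooth variety $T$, the corresponding fibre of $\cN^\natural\to\cS^\natural$, which is locally closed in the Hilbert scheme of $A$, has dimension less than $m$, and satisfies $\nu|_T=0$;
\item a point $u\in T$ such that $(A,X_u)$ is admissible and $\Gamma(X_u)=0$;
\item an arc $\gamma\colon\Spec\bC[[t]]\to T$ with $\gamma(0)=u$ and $\gamma'(0)\neq0$;
\item for each $i$, horizontal sections $v_{i,1},\dots,v_{i,r}$ of $\gamma^*\cV_i$, which are linearly independent at $t=0$ and satisfy $\bigwedge_jq_i(v_{i,j})=0$.
\end{itemize}

\emph{Step 2: an analytic family.} Extend the vectors $v_{i,j}(0)$ to horizontal holomorphic sections $\widetilde v_{i,j}$ of $\cV_i$ on a ball around $u$ in $T$. For each $i$, they span a horizontal subbundle $E_i$ of rank $r$. In characteristic zero, a formal horizontal section is determined by its initial value. Hence $\gamma^*\widetilde v_{i,j}=v_{i,j}$.

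The kernel of $\gamma^*\colon\cO^{\mathrm{an}}_{T,u}\to\bC[[t]]$ is a prime ideal, so it defines an irreducible analytic germ $Y$. This germ has positive dimension, because $\gamma$ is not constant. Each section $\bigwedge_jq_i(\widetilde v_{i,j})$ vanishes on $Y$. In other words, with $\cF_i=\ker q_i$, we have
\begin{equation}\label{eq:incidence}
E_i\cap\cF_i\neq0\quad\text{at every point of }Y,\text{ for }i=1,\dots,m.
\end{equation}
Let $\overline Z\subseteq T$ be the Zariski closure of $Y$. It is irreducible, of positive dimension, and contains $u$. Let $Z$ be its smooth locus. We replace $Y$ by a small connected open subset of its smooth locus which is contained in $Z$. It is still Zariski dense in $Z$.

\emph{Step 3: the monodromy over $Z$ is big.} We check the hypotheses of Theorem \ref{thm:monodromy}. Let $X$ be the geometric generic member of the family over $Z$. The stabilizer of every member lies in $A[r]$, and being stable under a given point of $A[r]$ is a closed condition. Since $u\in\overline Z$, we get $\Gamma(X)=0$. The pair $(A,X)$ is then admissible, as it has the same numerical invariants as $(A,X_u)$.

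Suppose that $X=X_0+x$, with $X_0$ defined over $\bC$. Since $\nu(X)=0$, equation \eqref{eq:nu} shows that $x\in A(\bC)$. Then $X$ itself is defined over $\bC$. This is impossible, because $Z$ is a subvariety of positive dimension of the Hilbert scheme.

Let $\chi_i$ be the monodromy character of $\cE_i$. Suppose that a positive power of $(\chi_1,\dots,\chi_m)$ is trivial on a non-zero abelian subvariety $B\subseteq A^m$. Then the line bundle underlying $\cE_1\boxtimes\dots\boxtimes\cE_m$ is torsion on $B$. As $A$ is simple, there is a non-zero homomorphism $A\to B$. Pulling back along it and taking a multiple, we find a non-zero homomorphism $\hA^m\to\hA$ which kills the point $(\cE_1,\dots,\cE_m)$. It belongs to some $\Hom_j$. It is therefore a limit of non-zero homomorphisms in $\Hom_j$ which kill $(L_1^p,\dots,L_m^p)$. For $p\geq j$, this contradicts Lemma \ref{lem:tuple}.

The flat bundle $\cV_i|_Z$ has regular singularities, and its local system is $R^n\pi_*\chi_i$ \cite{Del70}. By Theorem \ref{thm:monodromy}, the monodromy group of $\bigoplus_i\cV_i|_Z$ contains $G_1\times\dots\times G_m$.

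\emph{Step 4: conclusion.} The first and last graded pieces of the Hodge filtration of $\cV_i$ both have rank $r$, so $e\geq2r>0$. If $e=2r$, then $\Fil^1=\Fil^2$, because $n\geq2$. By Griffiths transversality, this subbundle of rank $r$ would be horizontal, contradicting the irreducibility of the monodromy. Hence $2r<e$.

We can now apply Proposition \ref{prop:AS} to \eqref{eq:incidence}. It gives $m\leq\dim Z\leq\dim T<m$, which is absurd.
\end{proof}

\section{Applications to \'etale homotopy types}

\subsection{Detecting the field of definition}

\begin{theorem}\label{thm:dichotomy}
Let $p$ be large. Let $(A,X)$ be an admissible pair of complexity at most $\delta$ over an algebraically closed field $K$ of characteristic $p$, with $A$ ordinary. The following are equivalent:
\begin{enumerate}
\item the pair $(A,X)$ is defined over $k$;
\item for every integer $c$, the sequence $\beta_N(X)-cN^{2g}$ is unbounded;
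\item the function $h_X$ is not constant outside any finite set.
\end{enumerate}
\end{theorem}
\begin{proof}
The function $h_X$ does not change under extension of algebraically closed fields. So (1) implies (2), by Lemma \ref{lem:sigma} and Corollary \ref{cor:jump}(1). That (2) implies (3) follows from \eqref{eq:dictionary}.

Assume that (1) fails. If $A$ is not isogenous to an abelian variety over $k$, then (3) fails by Corollary \ref{cor:jump}(2). Otherwise $A=B_K/H$, where $B$ is an ordinary abelian variety over $k$ and $H$ is a finite subgroup scheme of $B_K$. Since $B$ is ordinary, $H$ is the product of an \'etale subgroup and a subgroup of multiplicative type, and both are defined over $k$. So $A$ is defined over $k$. No translate of $X$ is defined over $k$, since (1) fails. Thus (3) fails by Theorem \ref{thm:ordinary}.
\end{proof}

\begin{rem}
Ordinarity was used only to exclude abelian varieties which are isogenous to one over $k$ without being defined over $k$. Consequently, the next theorem also holds for the admissible subvarieties of any one simple abelian variety over $k$, whatever its $p$-rank.
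\end{rem}

\subsection{The finiteness theorem}

\begin{theorem}\label{thm:finiteness}
Let $p$ be large. Consider admissible pairs $(A,X)$ over $k$ of complexity at most $\delta$, with $A$ ordinary.
\begin{enumerate}
\item Up to isomorphism, only finitely many of them have any given sequence $(\beta_N(X))_{p\nmid N}$.
\item Up to isomorphism, only finitely many of those with $A=\Alb(X)$ have any given \'etale homotopy type of $X$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Suppose that infinitely many pairwise non-isomorphic pairs have the same sequence $(\beta_N)$. Represent each of them by a point of $\cU(k)$. Let $S$ be an irreducible component of positive dimension of the closure of these points in $\cU_k$. The set $\Xi$ of chosen points lying in $S$ is dense in $S$.

Let $(A,X)$ be the geometric generic member of the family over $S$. A proper non-zero abelian subvariety of $A$ would spread out and specialize to points of $\Xi$, so $A$ is simple. Ordinarity is an open condition, and the order of the stabilizer is constant on a dense open subset of $S$. Hence $A$ is ordinary and $(A,X)$ is admissible.

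For each $N$, the sheaf $R^n\pi_*\bF_p$ of the family of covers $X_N$ is constructible. It is therefore locally constant on a dense open subset of $S$, and this subset meets $\Xi$. By proper base change, $\beta_N(X)=\beta_N$.

The pairs in $\Xi$ are defined over $k$, so the sequence $(\beta_N)$ satisfies condition (2) of Theorem \ref{thm:dichotomy}. Applying that theorem to the generic member, we find that $(A,X)$ is isomorphic to the base change of a pair over $k$. This isomorphism spreads out over a variety dominating $S$. Thus all closed fibres over a dense open subset of $S$ are isomorphic. That subset contains infinitely many points of $\Xi$, a contradiction.

(2) We may fix $n$, which takes finitely many values. If $A=\Alb(X)$, then $X\to A$ identifies the prime-to-$p$ parts of $\pi_1(X)^{\mathrm{ab}}/\mathrm{torsion}$ and $\pi_1(A)$. So $X_N$ is the cover defined by the quotient
\[ \pi_1(X)\to\big(\pi_1(X)^{\mathrm{ab}}/\mathrm{torsion}\big)\otimes\bZ/N\bZ. \]
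The \'etale homotopy type determines the fundamental group and the cohomology of every finite local system. It therefore determines each $\beta_N(X)$, and we conclude by (1).
\end{proof}

\begin{cor}\label{cor:hypersurfaces}
Fix $e\geq1$, and let $p$ be large with respect to $e$. Among the smooth hypersurfaces with $|\chi_{\mathrm{top}}|=e$ in simple ordinary abelian varieties of dimension at least four over $k$, only finitely many isomorphism classes have any given \'etale homotopy type.
\end{cor}
\begin{proof}
Such a hypersurface $X\subseteq A$ is ample, so $\pi_1(X)=\pi_1(A)$ by the Lefschetz theorem. Hence $(A,X)$ is an admissible pair, and the $\beta_N(X)$ are homotopy invariants. Moreover,
\[ e=(X^g)=g!\,h^0(A,\cO_A(X)). \]
The embedding given by $|3X|$ therefore bounds the complexity in terms of $e$. Now apply Theorem \ref{thm:finiteness}(1).
\end{proof}

\subsection{Non-closed points}

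\begin{theorem}\label{thm:nonclosed}
Let $A$ be a simple abelian variety of dimension $g\geq4$ over $k$, and let $M$ be an ample line bundle, with $p$ large with respect to $(M^g)$. Assume that the locus $U\subseteq|M|$ of smooth members has positive dimension. There is a finite set $\Xi\subseteq U(k)$ such that, for every irreducible closed $S\subseteq U$ containing $\Xi$, the geometric generic members over $S$ and over $U$ have the same \'etale homotopy type.
\end{theorem}
\begin{proof}
Let $\pi\colon\cX\to U$ be the universal hypersurface. For non-trivial $L\in\hA$, the sequence
\[ 0\to L\otimes M^{-1}\to L\to L|_{X_u}\to0 \]
shows that $H^i(X_u,L)=0$ for all $i\neq n$ and all $u\in U$. For $u\in U(k)$, let $D_u$ be the set of $L\in\hA\setminus\hA[p]$ such that Frobenius is not bijective from $H^n(X_u,L)$ to $H^n(X_u,L^p)$. It is closed in $\hA\setminus\hA[p]$.

Only finitely many translates of a given hypersurface lie in $|M|$. So no translate of the generic member of $U$ is defined over $k$, and $W=\bigcap_uD_u$ is finite by Theorem \ref{thm:ordinary}. By Noetherianity, $W=\bigcap_{u\in\Xi}D_u$ for a finite set $\Xi$.

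Call a rank one $\Fbar$-local system $\cL$ \emph{exceptional} if it is trivial or if its orbit meets $W$. There are finitely many of these. We add to $\Xi$ a point near which $R^i\pi_*\cL$ is locally constant, for all $i$ and all exceptional $\cL$.

Let $S\supseteq\Xi$ have generic point $\eta$. We claim that $R^i\pi_*\cL$ is locally constant near $\eta$ for all $i$ and all $\cL$. For exceptional $\cL$, this holds by construction. Otherwise $R^i\pi_*L=0$ for $i\neq n$, and each of the finitely many Frobenius maps along the orbit of $L$ is bijective at some point of $\Xi$, hence near $\eta$. The claim follows because the Riemann--Hilbert correspondence commutes with proper pushforward, and takes a vector bundle with bijective linearized Frobenius to a local system \cite{BP09}, \cite{Bau23}.

Since $\pi_1(A)$ is abelian, every $\bF_p$-local system on $A$ becomes an iterated extension of rank one local systems over $\Fbar$. Together with smooth and proper base change at the other primes, this shows that the higher direct images of every finite local system on $A$ are locally constant near $\eta$.

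Let $R$ be the strict Henselization of $U$ at $\eta$, and let $\overline\xi$ be a geometric generic point of $\Spec R$. Consider the maps
\[ X_{\overline\eta}\to\cX_R\leftarrow X_{\overline\xi}. \]
By proper base change and the Lefschetz theorem, all three fundamental groups are identified with $\pi_1(A)$. By the previous paragraph, both maps induce isomorphisms on the cohomology of every finite local system. They are therefore weak equivalences, by \cite[Theorem 4.3]{AM69}.
\end{proof}

\end{document}
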